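\documentclass[a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,algorithm,algorithmic,geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Om}{\Omega}
\newcommand{\smin}{\sigma_{\min}}
\DeclareMathOperator{\range}{range}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Sp}{span}

\title{The dominant eigenvalues of a non-symmetric matrix\\ in an optimal number of matrix--vector products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent\textbf{Abstract.}
We determine how many matrix--vector products are needed to compute $k$ eigenvalues of largest modulus of a non-symmetric matrix, together with their invariant subspace. For every $n\times n$ matrix $A$ with $\|A\|\le1$, a randomized algorithm uses $O(k\log n/\eps)$ products with $A$ and returns an exact partial Schur factorization for the $k$ dominant eigenvalues of a matrix within distance $\eps$ of $A$. No assumption is made on gaps, normality or diagonalizability. For large $n$, every algorithm that only multiplies by $A$ needs $\Omega(k\log n/\eps)$ products, even for normal matrices. The method combines polynomial filters, randomized Rayleigh--Ritz extraction and locking. One more factor $\log n$ in the cost brings its storage down to $k\,\mathrm{polylog}(n)$ vectors and a sequence of $k\times k$ sketches.

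\section{Introduction}

Given a large non-symmetric matrix $A\in\C^{n\times n}$ and $k\ll n$, a sparse eigensolver is expected to find a partial Schur factorization
\begin{equation}\label{eq:schur}
AQ=QT,\qquad Q^*Q=I_k,\qquad T\ \text{upper triangular},
\end{equation}
in which the diagonal of $T$ carries the $k$ wanted eigenvalues, by default those of largest modulus. The matrix is accessed through products $v\mapsto Av$, and only a few vectors can be stored. The standard tool is Sorensen's Implicitly Restarted Arnoldi method \cite{Sor}. De Damas and Grigori \cite{DG} lowered its orthogonalization cost with the sketched Gram--Schmidt process of \cite{BG}; see also \cite{NT,GKSS}.

The guarantees for these methods are conditional. For non-symmetric matrices, the convergence theorems of \cite{Sor,DG} concern fixed shifts whose filter polynomial already separates the wanted eigenvalues from the others. The bounds of \cite{BES} depend on this separation and on the departure from normality. Restarting with exact shifts can fail \cite{Emb}, Ritz values can behave arbitrarily \cite{DM}, and their analysis is still the subject of open problems \cite[Problems 3.4 and 3.5]{Simons}. For positive semidefinite matrices, in contrast, the picture is well understood. A random start yields the $k$ largest eigenvalues to accuracy $\eps\|A\|$ in $O(k\log n/\sqrt\eps)$ products whatever the gaps \cite{KW,MM}, and lower bounds of the same form are known \cite{SER}.

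For non-normal matrices one has to ask for a small backward error. Pseudospectral shattering \cite{BGKS} shows that a small random perturbation makes the eigenvalues simple and only polynomially ill conditioned, and this gives provable algorithms for dense matrices. Sparse perturbations also work \cite{SSZ}; an early version of that paper applied them to estimate the spectral radius by the power method. Perturbations are used to obtain backward error guarantees in \cite{DMMM} as well. The gaps created by shattering are, however, polynomially small in $n$, so that subspace iteration on the perturbed matrix may need more than $n$ steps. Shao \cite{Shao} showed that a Gaussian test space reliably extracts a simple eigenpair from a subspace that nearly contains it. Lower bounds for algorithms that cannot multiply by $A^*$ were proved for linear systems in \cite{DEM,CEMMU}.

In this article we settle the cost of \eqref{eq:schur} for arbitrary matrices. Let $\|A\|\le1$. We ask for $Q$ and $T$ such that, for some $E$ with $\|E\|\le\eps$,
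\begin{equation}\label{eq:goal}
(A+E)Q=QT\quad\text{and the diagonal of $T$ holds $k$ eigenvalues of largest modulus of $A+E$.}
\end{equation}
The second condition excludes misconvergence: the same nearby matrix has no larger eigenvalue that was missed. We prove that the number of products needed for \eqref{eq:goal} is
\begin{equation}\label{eq:theta}
\Theta\Big(\frac{k\log n}{\eps}\Big).
\end{equation}
The upper bound holds for all $n$, $k$ and $\eps$ (Theorem~\ref{th:main}). The lower bound holds for small $\eps$ and $n\ge(k/\eps)^{32}$, already for normal matrices (Theorem~\ref{th:lower}). Thus the loss of symmetry turns $1/\sqrt\eps$ into $1/\eps$, and the loss of normality costs nothing more in the worst case. To our knowledge, no bound of the form $\mathrm{poly}(k,\log n,1/\eps)$ was previously published for \eqref{eq:goal}. Rightmost eigenvalues cost at most one more factor $\log(1/\eps)$ (Corollary~\ref{cor:LR}), whereas an eigenvalue of smallest modulus needs $n^{\Omega(1)}$ products at constant accuracy (Proposition~\ref{prop:SM}).

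The main obstacle is deflation. Locking a vector with residual $\eps$ can move the remaining eigenvalues by much more than $\eps$, as a Jordan block shows. It can therefore create eigenvalues larger than those already locked, and these effects accumulate. We avoid the accumulation through a dichotomy. Once the well separated outer eigenvalues are removed, we examine discs of radius $O(\eps)$ along the spectral circle. If each disc contains fewer than $k$ eigenvalues, then all the outer eigenvectors can be computed to accuracy $n^{-C}$ from one block of $k$ vectors, and locking them is harmless. Otherwise one disc contains $k$ eigenvalues. In that case a single truncated SVD gives all $k$ vectors at once, and it provably creates no large eigenvalue (Lemma~\ref{lem:cluster}).

The analysis is in exact arithmetic and the constants are not optimized. It concerns a new algorithm, and does not assert the convergence of restarts with exact shifts.

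Section~\ref{sec:prelim} collects notation and tools. Section~\ref{sec:RR} treats extraction and locking. The algorithm is described in section~\ref{sec:alg} and analyzed in section~\ref{sec:analysis}. Section~\ref{sec:lower} contains the lower bounds.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notations}

Norms are Euclidean or spectral. We write $\Lambda(B)$ for the spectrum of $B$, $\rho(B)$ for its spectral radius, and $\sigma_j$ for the $j$th largest singular value. A Gaussian matrix has independent standard complex normal entries. Arithmetic is exact, and this includes the dense factorizations of small matrices.

\begin{definition}
A pair $(Q,T)$ with $Q^*Q=I_k$ and $T$ upper triangular is \emph{$\eps$-dominant} for $A$ if \eqref{eq:goal} holds for some $E$ with $\|E\|\le\eps$, eigenvalues being counted with multiplicity.
\end{definition}

\begin{lemma}\label{lem:slack}
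Let $(A+E)Q=QT$ with $Q^*Q=I_k$ and $T$ upper triangular. If the other $n-k$ eigenvalues of $A+E$ have modulus at most $\min_i|t_{ii}|+\nu$, where $\nu\ge0$, then $(Q,T)$ is $(\|E\|+\nu)$-dominant.
\end{lemma}
\begin{proof}
Complete $(Q,T)$ to a Schur form of $A+E$. Move each of the last $n-k$ diagonal entries towards $0$, by at most $\nu$, until its modulus is at most $\min_i|t_{ii}|$. This perturbation has norm at most $\nu$ and vanishes on $\range Q$.
\end{proof}

\subsection{Regular matrices}

\begin{definition}
A matrix $B$ of order at most $n$ is \emph{$\kappa$-regular} if its eigenvalues are simple, their mutual distances are at least $1/\kappa$, and its spectral projectors have norm at most $\kappa$.
\end{definition}

For such a matrix we write $B=\sum_i\lambda_iu_iw_i^*$ with $\|u_i\|=1$ and $\|w_i\|\le\kappa$. Then
\begin{equation}\label{eq:calc}
\|f(B)\|\le n\kappa\max_i|f(\lambda_i)|.
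\end{equation}
The matrices $[u_i]$ and $[w_i]^*$ are inverse to each other. Hence any matrix formed from distinct $u_i$, or from distinct $w_i$, has its singular values between $(\sqrt n\kappa)^{-1}$ and $\sqrt n\kappa$. The compression of $B$ to the orthogonal complement of an invariant subspace is again $\kappa$-regular, because its spectral projectors are compressions of those of $B$.

We use two published results. Here $\kappa_V$ is the condition number of the eigenvector matrix, which bounds the norms of the spectral projectors, and gap is the least distance between two eigenvalues.

\begin{theorem}\label{th:shatter}
Let $\|A\|\le1$.
\begin{enumerate}
\item[(a)] \emph{\cite[Theorem 1.4]{BGKS}} Let $\sqrt n\,\Xi$ be Gaussian and $0<\gamma<1/2$. With probability at least $1-12/n$, we have $\|\Xi\|\le4$, $\kappa_V(A+\gamma\Xi)\le n^2/\gamma$ and $\mathrm{gap}(A+\gamma\Xi)\ge\gamma^4/n^5$.
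\item[(b)] \emph{\cite[Corollary 1.3 with $\delta=n^{-3}$]{SSZ}} Let the entries of $\Xi$ be independent, each being standard complex normal with probability $[\log n\,\log(2n^3+n)]^3/n$ and zero otherwise. With probability $1-O(1/n)$, both $\kappa_V$ and $1/\mathrm{gap}$ of $A+n^{-3}\Xi$ are at most $\exp(O(\log^2n))$.
\end{enumerate}
\end{theorem}

Until section~\ref{sec:lower} we assume that $n$ exceeds an absolute constant, that $2k<n$, and that $1/n\le\eps\le1$. In the excluded cases, reading $A$ with $n$ products is within the bound \eqref{eq:theta}. Let $A_0$ be the perturbed matrix of (a) with $\gamma=\eps/8$, or that of (b). In case (b), Markov's inequality gives $\|\Xi\|_F\le n^{3/2}$ with probability $1-1/n$. In both cases there is a known $K\ge n^3$ such that, with probability $1-O(1/n)$,
\begin{equation}\label{eq:A0}
\|A_0-A\|\le\eps/2\quad\text{and}\quad A_0\ \text{is $(K/2)$-regular}.
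\end{equation}
The quantity $L:=\log K$ is $O(\log n)$ for the dense perturbation (a), and $O(\log^2n)$ for the sparse perturbation (b).

\begin{lemma}\label{lem:pert}
Let $B$ be $\kappa$-regular with $K/2\le\kappa\le K$, and let $\|F\|\le K^{-6}$. Then $B+F$ has exactly one eigenvalue within $K^{-4}$ of each eigenvalue of $B$, and it is $2\kappa$-regular.
\end{lemma}
\begin{proof}
By \eqref{eq:calc}, the eigenvalues of $B+xF$ for $0\le x\le1$ stay in the discs of radius $n\kappa\|F\|\le K^{-4}$ about the $\lambda_i$. These discs are disjoint, so continuity gives the first claim and the bound on the gaps. On the circle of radius $1/(2\kappa)$ about $\lambda_i$, the resolvent of $B$ has norm at most $2n\kappa^2\le K^{5/2}$, and $F$ changes it by at most $2/K$. The spectral projector therefore changes by at most $1$.
\end{proof}

\subsection{Gaussian sketching}

Let $G$ be Gaussian with at most $n$ rows and columns. Let $M$ be a fixed matrix with $j$ linearly independent columns, and let $\Om$ be Gaussian with $j$ rows. Each of the inequalities
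\begin{equation}\label{eq:gauss}
\|G\|\le K,\qquad \smin(\Om M)\ge\smin(M)/K
\end{equation}
fails with probability at most $n^2/K^2\le n^{-4}$. The first bound is Markov's inequality. The second follows by rotation invariance from the bound $\Pr(\smin\le x)\le jx^2$ for a $j\times j$ Gaussian matrix \cite{Edel}. We say that a statement holds \emph{typically} if it follows from $O(n)$ events of the form \eqref{eq:gauss}.

The algorithm has two integer parameters $a$ and $b$. They are absolute constants: first $a$ is chosen large enough, and then $b$ is chosen large enough in terms of $a$. We write
\[
x\lesssim y\quad\text{if}\quad x\le K^cy\ \text{ for an absolute constant $c$ that does not depend on $a$ or $b$.}
\]

\begin{lemma}\label{lem:filter}
Let $B$ be $K$-regular and let $f$ be a polynomial. Number the eigenvalues so that $|f(\lambda_1)|\ge|f(\lambda_2)|\ge\cdots$, and assume $f(\lambda_k)\ne0$. Let $X=f(B)G$, where $G$ is Gaussian with $k$ columns. Typically,
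\[
\smin(X)\gtrsim|f(\lambda_k)|\qquad\text{and}\qquad
\dist(u_i,\range X)\lesssim\frac{|f(\lambda_{k+1})|}{|f(\lambda_i)|}\quad(i\le k).
\]
\end{lemma}
\begin{proof}
Let $W=[w_1,\dots,w_k]$. By \eqref{eq:gauss}, $\smin(W^*G)\gtrsim1$. The first claim follows from the identity $W^*X=\diag(f(\lambda_1),\dots,f(\lambda_k))\,W^*G$. For $y=(W^*G)^{-1}e_i$ we have $\|y\|\lesssim1$ and
\[
Xy=f(\lambda_i)u_i+\sum_{l>k}f(\lambda_l)(w_l^*Gy)u_l,
\]
which gives the second claim.
\end{proof}

\section{Randomized Rayleigh--Ritz and its usage in locking}\label{sec:RR}

In this section $B$ is $K$-regular with $\|B\|\le2$, and $\tau:=K^{-a}$.

\subsection{Extracting accurate eigenpairs}

Algorithm~\ref{alg:RR} is the sketched Rayleigh--Ritz procedure \cite{NT,DG} with a square sketch, as in \cite{Shao}, followed by a sketched residual test. It needs only the small matrices $\Om X$, $\Om BX$, $h^*X$ and $h^*BX$.

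\begin{algorithm}[htbp]
\caption{Randomized Rayleigh--Ritz with acceptance test}\label{alg:RR}
\begin{algorithmic}[1]
\REQUIRE $X$ with $k$ linearly independent columns; a Gaussian matrix $\Om$ with $k$ rows and a Gaussian vector $h$, independent of each other and of $X$.
\STATE For each distinct eigenvalue $\theta$ of $(\Om X)^{-1}\Om BX$, take one eigenvector $y$ and let $x=Xy$.
\STATE Accept $(\theta,x)$ if $|h^*(B-\theta I)x|\le\tau|h^*x|$.
\end{algorithmic}
\end{algorithm}

Part (b) of the next lemma is a version of the main result of \cite{Shao}. We include a proof in our notation.

\begin{lemma}\label{lem:RR}
Typically the following hold.
\begin{enumerate}
\item[(a)] Let $(\theta,x)$ be accepted and scaled so that $\|x\|=1$. Then $\|(B-\theta I)x\|\lesssim\tau$, and there are an index $i$ and a scalar $c$ with $|c|=1$ such that $|\theta-\lambda_i|+\|x-cu_i\|\lesssim\tau$. We say that the pair \emph{belongs to} $\lambda_i$.
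\item[(b)] If $\dist(u_i,\range X)\lesssim K^{-b}$, then some accepted pair belongs to $\lambda_i$.
\end{enumerate}
\end{lemma}
\begin{proof}
The Ritz pairs are independent of $h$. By \eqref{eq:gauss}, an accepted pair has relative residual at most $K^2\tau$, and a Ritz pair with relative residual at most $\tau/K^2$ is accepted.

(a) For each $l$ we have $|\lambda_l-\theta|\,|w_l^*x|=|w_l^*(B-\theta I)x|\lesssim\tau$. Since $x=\sum_l(w_l^*x)u_l$, some $|w_i^*x|$ is at least $1/n$, and so $|\lambda_i-\theta|\lesssim\tau$. For large $a$ it follows that $|\lambda_l-\theta|\ge1/(2K)$ for $l\ne i$. Hence $|w_l^*x|\lesssim\tau$ for these $l$, which proves (a).

(b) Let $\lambda=\lambda_i$. Choose a unit vector $x_0\in\range X$ with $\omega:=\|x_0-u_i\|\lesssim K^{-b}$, and let $[x_0,X_1]$ be an orthonormal basis of $\range X$. We first show that
\[
J=[(B-\lambda I)X_1,\,-x_0]\quad\text{satisfies}\quad\smin(J)\gtrsim1 .
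\]
Given a vector $y$ and a scalar $\zeta$, put $v=X_1y$ and $e=(B-\lambda I)v-\zeta u_i$. Then $w_i^*e=-\zeta$, and $w_l^*e=(\lambda_l-\lambda)w_l^*v$ for $l\ne i$. Thus $|\zeta|\lesssim\|e\|$, and $v=cu_i+v'$ with $\|v'\|\lesssim\|e\|$. Since $v\perp x_0$, we have $|c|\le2\|v'\|$. Therefore
\[
\|(y,\zeta)\|\lesssim\|e\|\le\|J(y,\zeta)\|+\omega|\zeta|,
\]
and the last term can be absorbed on the left when $b$ is large.

By \eqref{eq:gauss}, $\mu:=\|(\Om J)^{-1}\|\,\|\Om\|\lesssim1$. The Ritz condition $\Om(B-(\lambda+\zeta)I)(x_0+X_1y)=0$ is the fixed point equation
\[
(y,\zeta)=(\Om J)^{-1}\Om\big(\zeta X_1y-(B-\lambda I)x_0\big).
\]
We have $\|(B-\lambda I)x_0\|\le4\omega$, and $16\mu^2\omega\le1$ for large $b$. So the right-hand side maps the ball of radius $8\mu\omega$ into itself, and Brouwer's theorem gives a solution in this ball. The Ritz value $\theta=\lambda+\zeta$ has a one-dimensional eigenspace, because $\Om(B-\theta I)X_1$ differs from the first $k-1$ columns of $\Om J$ by $\zeta\Om X_1$ and so has full rank. The algorithm therefore finds this pair. Its residual is $\lesssim\omega$, so it is accepted when $b$ is large in terms of $a$.
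\end{proof}

\subsection{Locking}

By Lemma~\ref{lem:RR}(a), two accepted pairs belong to the same eigenvalue exactly when their values differ by less than $1/(2K)$. Duplicates can thus be recognized.

\begin{lemma}\label{lem:lock}
Let $(\theta_1,x_1),\dots,(\theta_j,x_j)$ be accepted pairs with $\|x_l\|=1$ that belong to distinct eigenvalues. They may come from different runs of Algorithm~\ref{alg:RR}. Let $\hat X=[x_1,\dots,x_j]=\hat Q\hat R$ be a QR factorization, let $\Theta=\diag(\theta_l)$, and put $\hat T=\hat R\Theta\hat R^{-1}$. Then $(B+F)\hat Q=\hat Q\hat T$ for a matrix $F$ that vanishes on $(\range\hat Q)^\perp$ and satisfies $\|F\|\le K^{-6}$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:RR}(a), $\hat X$ is within distance $\lesssim\tau$ of a matrix of distinct unit eigenvectors. Hence $\smin(\hat X)\gtrsim1$ for large $a$. The matrix $F=-(B\hat X-\hat X\Theta)\hat X^\dagger$ has the required properties, since $\|F\|\lesssim\tau=K^{-a}$.
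\end{proof}

We refer to the computation of $(\hat Q,\hat T)$ as \emph{locking} these pairs.

\section{The randomized eigensolver}\label{sec:alg}

\subsection{Main algorithm}

We set
\begin{equation}\label{eq:param}
\eta=\eps/1000,\qquad\beta=50\eta,\qquad t=\lceil2bL/\eta\rceil,\qquad s=\lceil b\log_2K\rceil .
\end{equation}
For $R>0$ and $|z|=R$ we use the filter polynomial
\begin{equation}\label{eq:phi}
\varphi_z(\lambda)=\Big(\frac{1-(\lambda/z)^p}{z-\lambda}\Big)^s,\qquad p=\lceil3R/\eta\rceil,
\end{equation}
whose degree is less than $ps$. If $|\lambda|\le R-\eta$, then $|\lambda/z|^p\le e^{-3}<0.05$, and therefore
\begin{equation}\label{eq:phibound}
\Big(\frac{0.95}{|z-\lambda|}\Big)^s\le|\varphi_z(\lambda)|\le\Big(\frac{1.05}{|z-\lambda|}\Big)^s .
\end{equation}
So $\varphi_z$ acts like $s$ steps of shift-and-invert at $z$.

\begin{algorithm}[htbp]
\caption{Dominant partial Schur factorization}\label{alg:main}
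\begin{algorithmic}[1]
\REQUIRE Products with $A$, where $\|A\|\le1$; the number $k$; the tolerance $\eps$.
\STATE Draw the perturbation that defines $A_0$.
\STATE\label{l:first} By subspace iteration, compute an orthonormal basis of $\range(A_0^tG_0)$, with $G_0$ Gaussian of size $n\times k$. Apply Algorithm~\ref{alg:RR} to it, with $B=A_0$. Lock the accepted pairs, without duplicates, to obtain $(Q_1,T_1)$.
\STATE\label{l:radius} Let $B$ be the compression of $A_0$ to $(\range Q_1)^\perp$. Set $R=\|B^tg\|^{1/t}+2\eta$ with $g$ Gaussian. Let $\mathcal Z$ consist of $\lceil2\pi R/\eta\rceil$ equispaced points on the circle $|z|=R$.
\STATE\label{l:second} Draw new Gaussian $G$, $\Om$, $h$, where $G$ has $k$ columns and $\Om$ has $k$ rows. Record $\Om B^jG$ and $h^*B^jG$ for $0\le j\le ps$. Write $X_z=\varphi_z(B)G$; these matrices are not formed.
\IF{$\smin(\Om X_z)\ge(20\eta)^{-s}$ for some $z\in\mathcal Z$}
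\STATE\label{l:cluster} For one such $z$, form $X_z$ and compute $(Q_2,T_2)$ as in Lemma~\ref{lem:cluster} below.
\ELSE
\STATE\label{l:sparse} Apply Algorithm~\ref{alg:RR} to every $X_z$, $z\in\mathcal Z$, and discard duplicates. Keep the $k$ accepted values of largest modulus, or all of them if there are fewer. Form their vectors and lock them to obtain $(Q_2,T_2)$.
\ENDIF
\STATE\label{l:schur} Compute a Schur form, ordered by decreasing modulus, of
$H=\left[\begin{smallmatrix}T_1&Q_1^*A_0Q_2\\0&T_2\end{smallmatrix}\right]$.
Return its leading $k\times k$ block $T$, and the product $Q$ of $[Q_1,Q_2]$ with its first $k$ Schur vectors.
\end{algorithmic}
\end{algorithm}

The method is given in Algorithm~\ref{alg:main}. Line~\ref{l:first} removes the eigenvalues whose moduli are well separated from the $(k+1)$st. Line~\ref{l:radius} places a circle just outside the remaining spectrum. The test on $\smin(\Om X_z)$ then decides whether some point of this circle has $k$ eigenvalues within distance $O(\eta)$.

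\subsection{Cost and storage of the sketched quantities}\label{sec:cost}

A product with $B$ costs one product with $A$, one with the perturbation, and a projection. The matrices $\Om X_z$, $\Om BX_z$, $h^*X_z$ and $h^*BX_z$ are linear combinations of the data recorded on line~\ref{l:second}. All the $O(1/\eps)$ filters are thus examined with a single run of the recurrence $G\mapsto BG$, as in filter diagonalization \cite{WN}. The vectors needed on line~\ref{l:cluster} or~\ref{l:sparse} have the form $\sum_jB^jGc_j$ with known coefficients. There are at most $k$ of them, and they are accumulated during a second run of the same recurrence.

We show below that $R\le3$, so that $t$ and $ps$ are $O(L/\eps)$. The algorithm therefore uses $O(kL/\eps)$ products with $A$. Besides the perturbation, it stores $O(k^2L/\eps)$ scalars and $O(k)$ vectors, except on line~\ref{l:cluster}, where it stores $O(kL)$ vectors. The sparse perturbation has $O(n\log^6n)$ nonzero entries with high probability. With this choice, the arithmetic outside the products with $A$ is $nk^2\eps^{-1}\mathrm{polylog}(n)$.

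\section{Analysis of the algorithm}\label{sec:analysis}

\subsection{An invariant subspace inside a cluster}

The following deterministic lemma is the only step in which a perturbation of size comparable to $\eps$ is used for deflation. It needs no gap, either between eigenvalues or between singular values. Its mechanism recalls the preservation of stability under balanced truncation \cite{PS}.

\begin{lemma}\label{lem:cluster}
Let $B$ be $K$-regular, $|z|\ge\rho(B)$, $\beta>0$ and $N=(B-zI)/\beta$. Let $X$ have $k$ columns and satisfy
\[
\|N^{s+1}X\|\le\xi\,\smin(X),\qquad\smin(X)>0,\qquad\xi<1/(nK).
\]
Let $Q_2\Sigma V^*$ be a rank-$k$ truncated SVD of $Y=[X,NX,\dots,N^sX]$. Let $S$ be the block shift matrix of order $k(s+1)$, with $I_k$ on its first block subdiagonal, and put
\[
T_2=zI+\beta\,\Sigma V^*SV\Sigma^{-1}.
\]
Then there is a matrix $F$ with $\|F\|\le2\beta$ such that
\begin{enumerate}
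\item[(a)] $(B+F)Q_2=Q_2T_2$, and the eigenvalues of $T_2$ lie within $\beta$ of $z$;
\item[(b)] $\rho(B+F)<|z|+3\beta$.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $NY=YS+\Delta$ with $\Delta=[0,\dots,0,N^{s+1}X]$. Since $\sigma_k(Y)\ge\smin(X)$,
\begin{equation}\label{eq:Delta}
\|\Delta\|\,\|\Sigma^{-1}\|\le\xi .
\end{equation}
Let $\Pi=I-VV^*$, so that $Y=Q_2\Sigma V^*+Y\Pi$ and $\|Y\Pi\|\le\sigma_k(Y)$. From $Q_2=YV\Sigma^{-1}$ we obtain
\[
NQ_2=Q_2\Sigma V^*SV\Sigma^{-1}+\Psi,\qquad\Psi=(Y\Pi S+\Delta)V\Sigma^{-1},\qquad\|\Psi\|\le1+\xi .
\]
Take $F=-\beta\Psi Q_2^*$. Then $(B+F)Q_2=Q_2T_2$. The matrix $(T_2-zI)/\beta$ is similar to the contraction $V^*SV$, which proves (a).

For (b), let $|\zeta|\ge|z|+3\beta$, and set
\[
\mathcal R=(\zeta I-B)^{-1},\qquad D=\big((\zeta-z)I-\beta S\big)^{-1}.
\]
Then $\beta\|\mathcal R\|\le nK/3$ by \eqref{eq:calc}, and $\beta\|D\|\le1/2$. Since $\zeta I-B-F=(\zeta I-B)(I+\beta\mathcal R\Psi Q_2^*)$, it suffices to show that $I_k+\beta Q_2^*\mathcal R\Psi$ is invertible. The relation $NY=YS+\Delta$ can be rewritten as $\mathcal RY=(Y+\beta\mathcal R\Delta)D$. Together with $Q_2^*Y=\Sigma V^*$, this gives
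\[
\Sigma^{-1}\big(\beta Q_2^*\mathcal R\Psi\big)\Sigma
=\beta V^*D\Pi SV+\beta\,\Sigma^{-1}Q_2^*\mathcal R\Delta\,(\beta D\Pi S+I)V .
\]
The first term has norm at most $1/2$. By \eqref{eq:Delta}, the second has norm at most $\frac{nK}3\cdot\xi\cdot\frac32<\frac12$. So $\beta Q_2^*\mathcal R\Psi$ has spectral radius less than $1$, and $\zeta$ is not an eigenvalue of $B+F$.
\end{proof}

\subsection{A convergence result for arbitrary matrices}

\begin{theorem}\label{th:main}
Let $A\in\C^{n\times n}$ satisfy $\|A\|\le1$. With probability $1-O(1/n)$, Algorithm~\ref{alg:main} returns an $\eps$-dominant pair $(Q,T)$ for $A$, at the following cost.
\begin{enumerate}
\item[(a)] With the dense perturbation, it uses $O(k\log n/\eps)$ products with $A$.
\item[(b)] With the sparse perturbation, it uses $O(k\log^2n/\eps)$ products with $A$ and $nk^2\eps^{-1}\mathrm{polylog}(n)$ further operations. It stores $k\,\mathrm{polylog}(n)$ vectors and $O(k^2\log^2n/\eps)$ further scalars.
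\end{enumerate}
\end{theorem}
\begin{proof}
The costs were counted in section~\ref{sec:cost}. We use $O(1/\eta)=O(n)$ statements that hold typically, each for random matrices that are independent of the earlier steps. Together with \eqref{eq:A0}, they all hold with probability $1-O(1/n)$, and we assume that they do. Note that $\|A_0\|\le3/2$ and $2K^{-4}\le\eta$.

\emph{Step 1: the outer eigenvalues.} Number the eigenvalues $\lambda_i$ of $A_0$ by decreasing modulus. They are simple, so $\lambda_k\ne0$. If $|\lambda_i|\ge|\lambda_{k+1}|+\eta$, then $i\le k$ and
\[
|\lambda_{k+1}/\lambda_i|^t\le e^{-\eta t/2}\le K^{-b}.
\]
By Lemmas~\ref{lem:filter} and~\ref{lem:RR}, a pair belonging to $\lambda_i$ is locked on line~\ref{l:first}. By Lemma~\ref{lem:lock}, there is a matrix $A_1=A_0+F_1$ with $\|F_1\|\le K^{-6}$ and $A_1Q_1=Q_1T_1$. As $F_1$ vanishes on $(\range Q_1)^\perp$, the matrix $B$ of line~\ref{l:radius} is also the compression of $A_1$. So $\Lambda(A_1)=\Lambda(T_1)\cup\Lambda(B)$.

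By Lemma~\ref{lem:pert}, $A_1$ and $B$ are $K$-regular, and $r:=\rho(B)$ is at most $|\lambda_{k+1}|+\eta+K^{-4}$. The same lemma shows that $A_1$ has at least $k$ eigenvalues of modulus at least $|\lambda_{k+1}|-K^{-4}$. Hence
\begin{equation}\label{eq:count}
\Lambda(T_1)\cup\Lambda(B)\ \text{contains at least $k$ points of modulus at least } r-2\eta .
\end{equation}
Also, $B$ has order at least $n-k>k$, and $\|B\|\le3/2$.

\emph{Step 2: the circle.} By \eqref{eq:calc} and Lemma~\ref{lem:filter} with one column, $r^t\lesssim\|B^tg\|\lesssim r^t$. For large $b$, the choice of $t$ gives $\big|\|B^tg\|^{1/t}-r\big|\le\eta$. Therefore
\[
r+\eta\le R\le r+3\eta\le3 .
\]
In particular \eqref{eq:phibound} holds on $\Lambda(B)$ for every $z\in\mathcal Z$, and each $X_z$ has rank $k$. Every eigenvalue of $B$ of modulus at least $r-2\eta$ lies within $6\eta$ of a point of $\mathcal Z$.

We now show that in both branches there is a matrix $F_2$, acting on $(\range Q_1)^\perp$, such that
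\begin{gather}
(B+F_2)Q_2=Q_2T_2,\qquad\|F_2\|\le100\eta,\qquad\rho(B+F_2)\le r+153\eta,\label{eq:F2}\\
H\ \text{has at least $k$ eigenvalues of modulus at least } r-49\eta .\label{eq:H}
\end{gather}

\emph{Step 3: a cluster is detected.} Suppose that $\smin(\Om X_z)\ge(20\eta)^{-s}$. Then $\smin(X_z)\gtrsim(20\eta)^{-s}$. By \eqref{eq:phibound}, on $\Lambda(B)$ we have
\[
\big|(\lambda-z)/\beta\big|^s\,|\varphi_z(\lambda)|\le(1.05/\beta)^s .
\]
With $N=(B-zI)/\beta$ we have $\|N\|\lesssim1$, so \eqref{eq:calc} gives $\|N^{s+1}X_z\|\lesssim(1.05/\beta)^s$. Since $\beta=50\eta$,
\[
\|N^{s+1}X_z\|/\smin(X_z)\lesssim0.42^s\le K^{-b}.
\]
For large $b$, Lemma~\ref{lem:cluster} applies. It gives \eqref{eq:F2}, because $2\beta=100\eta$ and $R+3\beta\le r+153\eta$. The $k$ eigenvalues of $T_2$ have modulus at least $R-\beta\ge r-49\eta$, which is \eqref{eq:H}.

\emph{Step 4: no cluster is detected.} Let $\lambda$ be an eigenvalue of $B$ with $|\lambda|\ge r-2\eta$, and choose $z\in\mathcal Z$ with $|z-\lambda|\le6\eta$. Then $|\varphi_z(\lambda)|\ge(7\eta)^{-s}$. Let $f_k$ be the $k$th largest value of $|\varphi_z|$ on $\Lambda(B)$. By Lemma~\ref{lem:filter} and \eqref{eq:gauss},
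\[
f_k\lesssim\smin(X_z)\lesssim\smin(\Om X_z)<(20\eta)^{-s}.
\]
Thus $f_k/|\varphi_z(\lambda)|\lesssim(7/20)^s\le K^{-b}$. So $\lambda$ is among the $k$ eigenvalues with the largest values of $|\varphi_z|$. By Lemma~\ref{lem:filter}, its eigenvector is within distance $\lesssim K^{-b}$ of $\range X_z$. By Lemma~\ref{lem:RR}, some accepted pair belongs to $\lambda$.

Every eigenvalue of $B$ of modulus at least $r-2\eta$ is therefore represented on line~\ref{l:sparse}, by a value of modulus at least $r-3\eta$. Either all these values are kept, or $k$ values of modulus at least $r-3\eta$ are kept. In view of \eqref{eq:count}, both possibilities give \eqref{eq:H}. Lemmas~\ref{lem:lock} and~\ref{lem:pert} give \eqref{eq:F2}.

\emph{Step 5: dominance.} Extend $F_2$ by zero on $\range Q_1$, and let $A_2=A_1+F_2$. Then
\[
A_2[Q_1,Q_2]=[Q_1,Q_2]H,\qquad\Lambda(A_2)=\Lambda(T_1)\cup\Lambda(B+F_2),
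\]
with multiplicities. The output of line~\ref{l:schur} satisfies $A_2Q=QT$, and $\min_i|t_{ii}|\ge r-49\eta$ by \eqref{eq:H}. Any other eigenvalue of $A_2$ is of one of two kinds. Either it is an eigenvalue of $H$ that was not selected, and its modulus is at most $\min_i|t_{ii}|$. Or it is an eigenvalue of $B+F_2$, and its modulus is at most $r+153\eta$. So Lemma~\ref{lem:slack} applies with $\nu=202\eta$. The total backward error is at most
\[
\eps/2+K^{-6}+100\eta+202\eta<\eps .\qedhere
\]
\end{proof}

\subsection{Rightmost eigenvalues}

\begin{corollary}\label{cor:LR}
Let $\|A\|\le1$. With probability $1-O(1/n)$, and using $O(k\log n\,\log(2/\eps)/\eps)$ products, one can compute an exact partial Schur factorization for $k$ eigenvalues of largest real part of a matrix within $\eps$ of $A$.
\end{corollary}
\begin{proof}
Let $f$ be a Taylor polynomial of degree $O(\log(2/\eps))$ with $\|f(A)-e^{A/4}\|\le\eps/20$. Apply Theorem~\ref{th:main} to $f(A)/2$ with tolerance $\eps/40$. This gives $MQ=Q(2T)$, where $\|M-e^{A/4}\|\le\eps/10$ and $2T$ carries $k$ eigenvalues of largest modulus of $M$. Both $M$ and $e^{A/4}$ lie in the ball $\|X-I\|\le1/2$, on which the power series of the logarithm is $2$-Lipschitz. Hence $\tilde A=4\log M$ satisfies $\|\tilde A-A\|\le\eps$ and $\tilde AQ=Q\cdot4\log(2T)$. The matrix $\log(2T)$ is upper triangular, and $\operatorname{Re}\log\mu=\log|\mu|$.
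\end{proof}

\section{Lower bounds}\label{sec:lower}

We consider randomized algorithms that access $A$ only through products $v\mapsto Av$. The queries may be adaptive, and all other computation and storage are free. This model includes the Arnoldi method with any restarting or sketching strategy.

\subsection{Reduction to Krylov queries}

Let $A=ODO^*$, where $D$ is a fixed diagonal matrix and $O$ is Haar unitary. Let $U$ consist of the first $k$ columns of $O$. To prove a lower bound for this distribution we may fix the random choices of the algorithm. We may also take its queries $v_1,\dots,v_m$ to be orthonormal. Write $V_i=[v_1,\dots,v_i]$ and
\[
M_i=V_i^*U,\qquad S_i=M_i^*M_i=U^*V_iV_i^*U\in\C^{k\times k}.
\]
The next lemma is a form of the simulation argument of \cite{Chewi}, which is also used in \cite{DEM,CEMMU}.

\begin{lemma}\label{lem:sim}
Let $2m<n$, and let $\sqrt n\,G=\sqrt n\,[g_1,\dots,g_m]$ be Gaussian and independent of $O$. Without changing the law of the eigenvalues of $S_m$, we may assume that
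\begin{equation}\label{eq:span}
v_i\in\Sp\{g_1,\dots,g_i,Av_1,\dots,Av_{i-1}\}\qquad(1\le i\le m).
\end{equation}
\end{lemma}
\begin{proof}
We run the algorithm on $\hat A=W^*AW$, where the unitary matrix $W$ starts as $I$ and is updated during the run. A query $\hat v$ to $\hat A$ is answered through the query $v=W\hat v$ to $A$.

Before step $i$, let $\mathcal K$ be the span of the earlier queries to $\hat A$ and their answers. Write $\hat v_i=x+\alpha f$, with $x\in\mathcal K$ and $f$ a unit vector orthogonal to $\mathcal K$. Choose a unitary matrix $W'$ that fixes $\mathcal K$ pointwise and maps $f$ to the normalized projection of $W^*g_i$ on $\mathcal K^\perp$. Replace $W$ by $WW'$. The earlier queries and answers are unchanged, and $v_i$ satisfies \eqref{eq:span} by induction.

Conditionally on the earlier queries and answers, the law of $O$ in the original run is invariant under left multiplication by unitary matrices that fix $\mathcal K$ pointwise. The matrix $W'$ depends only on $G$ and on these queries and answers. By induction, given $G$, the matrix $W^*O$ and the transcript have the same joint law as $O$ and the transcript in the original run. Finally, $(W^*U)^*\hat v_j=U^*v_j$ for all $j$.
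\end{proof}

From now on $D=\diag(\lambda I_k,\gamma C)$, where $C$ is the diagonal matrix of the $(n-k)$th roots of unity and $\gamma>0$. We assume that $k\le m\le n^{1/16}$ and that $n$ is large. Put
\[
\xi=n^{-1/4},\qquad P=UU^*,\qquad\hat C=O\diag(0,C)O^*,
\]
so that $A=\lambda P+\gamma\hat C$. Let $G'=(I-P)G$ and $\Gamma=[G',\hat CG',\dots,\hat C^mG']$.

The powers $C^j$ with $0<|j|\le m$ have trace zero. Each entry of $\Gamma^*\Gamma-I$ thus has second moment at most $1/n+k^2/n^2\le2/n$, and there are at most $4m^4$ entries. Also $\mathbb E\|U^*G\|_F^2=km/n$. By Markov's inequality, with probability at least $1-9\xi$,
\begin{equation}\label{eq:good}
\|\Gamma^*\Gamma-I\|\le\xi\qquad\text{and}\qquad\|U^*G\|\le\xi .
\end{equation}
By \eqref{eq:span}, every $v\in\range V_m$ has the form $v=\sum_{j<m}A^jGc_j$. Then $(I-P)v=\Gamma c$, where $c$ has the blocks $\gamma^jc_j$ for $j<m$ and a last block equal to zero. Under \eqref{eq:good}, $\|c\|\le2\|v\|$.

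\subsection{Eigenvalues of largest and smallest modulus}

The use of a determinant to measure progress in the next proof follows \cite{SER}.

\begin{theorem}\label{th:lower}
Let $\eps\le1/24$ and $n\ge(k/\eps)^{32}$. Consider an algorithm that, for every normal $A\in\C^{n\times n}$ with $\|A\|\le1$, returns an $\eps$-dominant pair of order $k$ with probability at least $1/2$. Then it uses at least $k\log n/(100\eps)$ products with $A$ in the worst case.
\end{theorem}
\begin{proof}
Take $\lambda=1$ and $\gamma=1-6\eps\ge3/4$. Suppose that the algorithm uses $q<k\log n/(100\eps)$ products. Append $k$ queries so that $\range V_m$ contains the range of the output $Q$, where $m=q+k$. The hypotheses give $\log n>100$, $5\xi\le\eps$, and
\begin{equation}\label{eq:m}
m<\frac{k\log n}{90\,\eps}\le n^{1/16}.
\end{equation}

\emph{A correct output overlaps $U$.} Let $\|E\|\le\eps$. Since $A$ is normal, $A+E$ has exactly $k$ eigenvalues within $\eps$ of $1$, and its other eigenvalues have modulus at most $1-5\eps$. On the circle $|\zeta-1|=3\eps$, the resolvents of $A$ and $A+E$ have norms at most $1/(3\eps)$ and $1/(2\eps)$. The spectral projector of $A+E$ for the $k$ dominant eigenvalues is therefore within $1/2$ of $P$. So a correct output has $\smin(U^*Q)\ge1/2$, and then $S_m\succeq I/4$. By Lemma~\ref{lem:sim}, there is an outcome in which \eqref{eq:span}, \eqref{eq:good} and $S_m\succeq I/4$ all hold. We fix this outcome.

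\emph{The overlap grows slowly.} Let $v\in\range V_m$ and $(I-P)v=\Gamma c$ as above. Then $\hat Cv=\Gamma c^+$, where $c^+$ is $c$ shifted by one block, so that its first block is zero. By \eqref{eq:good},
\[
\|G^*\hat Cv\|=\|G'^*\Gamma c^+\|\le\xi\|c\|\le2\xi\|v\|,\qquad\|G^*Pv\|\le\xi\|v\| .
\]
Hence $\|G^*Av\|\le3\xi\|v\|$. Moreover $G^*G\succeq(1-\xi)I$ and $\|Av\|\ge\gamma\|v\|$. It follows that $Z_i=[G,\gamma^{-1}AV_i]$ satisfies $Z_i^*Z_i\succeq(1-5\xi)I$.

By \eqref{eq:span}, $V_{i+1}=Z_iY_i$ for some matrix $Y_i$, and $\|Y_i\|^2\le(1-5\xi)^{-1}$ because $V_{i+1}$ is orthonormal. Using $U^*A=U^*$, we obtain
\[
S_{i+1}\preceq\frac{U^*Z_iZ_i^*U}{1-5\xi}\preceq\frac{\xi^2I+\gamma^{-2}S_i}{1-5\xi}.
\]
We have $\gamma^{-2}\le e^{16\eps}$, $(1-5\xi)^{-1}\le e^{2\eps}$ and $2\xi\le18\eps$. Therefore
\[
S_{i+1}+\xi I\preceq e^{18\eps}(S_i+\xi I).
\]
Now $S_{i+1}-S_i$ has rank at most one. So $(S_i+\xi I)^{-1}(S_{i+1}+\xi I)$ has at least $k-1$ eigenvalues equal to $1$, and its determinant is at most $e^{18\eps}$. Starting from $S_0=0$, we conclude that
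\[
4^{-k}\le\det(S_m+\xi I)\le\xi^ke^{18\eps m}.
\]
This gives $18\eps m\ge k(\frac14\log n-\log4)\ge0.23\,k\log n$, which contradicts \eqref{eq:m}.
\end{proof}

Theorems~\ref{th:main}(a) and~\ref{th:lower} together prove \eqref{eq:theta}.

In the experiments of \cite{DG}, both the deterministic and the randomized restarted solver failed to converge on some problems that ask for eigenvalues of smallest modulus. In the worst case such behavior cannot be avoided; see \cite{DEM} for the analogous statement about linear systems.

\begin{proposition}\label{prop:SM}
Let $n$ be large. Consider an algorithm that, for every normal $A$ with $\|A\|\le1$, returns with probability at least $1/2$ an eigenvector for an eigenvalue of smallest modulus of some $A+E$ with $\|E\|\le1/6$. Then it uses more than $n^{1/16}-1$ products with $A$ in the worst case.
\end{proposition}
\begin{proof}
Take $k=1$, $\lambda=0$ and $\gamma=1$, and append one query so that $\range V_m$ contains the output. Suppose that $m\le n^{1/16}$. On the circle $|\zeta|=1/2$, the resolvents of $A$ and $A+E$ have norms at most $2$ and $3$. As in the previous proof, a correct output forces $S_m\ge1/4$. On the other hand, $U^*A=0$. Under \eqref{eq:span} and \eqref{eq:good}, every $v=\sum_jA^jGc_j$ in $\range V_m$ therefore satisfies
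\[
|U^*v|=|U^*Gc_0|\le2\xi\|v\| .
\]
So $S_m\le4\xi^2$ with probability at least $1-9\xi$, which is a contradiction.
\end{proof}

\end{document}
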